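\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Leb}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scalar}[1]{\langle #1 \rangle}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\brac}[1]{\left( #1 \right)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title{$L^q$-Zonoids and the $L^p$-Minkowski Problem\\ for Negative $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
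\maketitle

\begin{abstract}
Let $K \subset \R^n$ be an $L^q$-zonoid, $1 \leq q \leq 2$, that is, a convex body whose dual norm embeds isometrically in $L^q$. We prove that $K$ satisfies the even $L^p$-Minkowski inequality for all $p \geq -n(q-1)$, and that this exponent is optimal for every $n$ and $q$. The resulting family of sharp affine inequalities joins the log-Minkowski inequality for zonoids ($q=1$) to the Blaschke--Santal\'o inequality ($q=2$). We also prove that $K$ is determined among origin-symmetric convex bodies by its $L^p$ surface-area measure whenever $-n(q-1) < p < 0$, and for $1<q<2$ we find all solutions and all equality cases at the critical exponent. No smoothness or curvature bounds are assumed. It follows that every zonoid is within distance $1+\eps$ of a body for which uniqueness holds down to $p$ of order $-\eps n/\log n$. The proof is global from the outset, and rests on writing the cofactor matrix of $D^2 h_K^q$ as a mixture of centered Gaussian functions.
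\end{abstract}

\section{Introduction}

One of the basic problems of the Brunn--Minkowski theory is to decide when a convex body can be recovered from its $L^p$ surface-area measure. If $K \subset \R^n$ has the origin in its interior, support function $h_K$ and surface-area measure $S_K$, this is the measure
\[
S_p K := h_K^{1-p} S_K
\]
on the unit sphere $\Sp$, introduced by Lutwak \cite{Lutwak}. The $L^p$-Minkowski problem is the equation $S_p L = \mu$ for an unknown body $L$. It is of Monge--Amp\`ere type, and for $p<1$ its solutions are the self-similar shapes of an anisotropic flow by the power $\frac{1}{1-p}$ of the Gauss curvature. We write $V$ for volume, $V_K := \frac{1}{n} S_0 K$ for the cone-volume measure, and $\K_e$ for the class of origin-symmetric convex bodies in $\R^n$, $n \geq 2$.

We study two properties of a given $K \in \K_e$. The first is \emph{uniqueness in the even $L^p$-Minkowski problem}:
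\begin{equation} \label{eq:U}
L \in \K_e \, , \;\; S_p L = S_p K \;\; \Rightarrow \;\; L = K .
\end{equation}
The second is the \emph{even $L^p$-Minkowski inequality}:
\begin{equation} \label{eq:M}
\brac{ \frac{1}{V(K)} \int_{\Sp} \brac{\frac{h_L}{h_K}}^p dV_K }^{\frac{1}{p}} \geq \brac{\frac{V(L)}{V(K)}}^{\frac{1}{n}} \qquad \forall L \in \K_e .
\end{equation}
For $p=0$ the left-hand side is understood as a geometric mean. By Jensen's inequality, (\ref{eq:M}) gets stronger as $p$ decreases.

For $p \geq 1$ these questions belong to the classical theory. The validity of (\ref{eq:M}) for $p=0$ and all $K \in \K_e$ is the log-Minkowski conjecture of B\"or\"oczky--Lutwak--Yang--Zhang \cite{BLYZ12,BLYZ13}. A proof was recently given in a preprint of OpenAI \cite{OpenAI}, and Liu--Sun--Xiong \cite{LSX} went on to settle the equality cases and the uniqueness question for $p \geq 0$.

What remains is the range $p<0$, where the answer depends on the body. For the cube, (\ref{eq:M}) fails for every $p<0$. For an ellipsoid it holds all the way down to $p=-n$, where it is the Blaschke--Santal\'o inequality. The problem is thus to find out how far below zero a given body can go. We give a sharp answer for a classical scale of convex bodies lying between these two examples.

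\subsection{Main Results}

Let $1 \leq q \leq 2$, and let $q'$ be the conjugate exponent. A body $K \in \K_e$ is an \emph{$L^q$-zonoid}, written $K \in \Z_q$, if
\begin{equation} \label{eq:zonoid}
h_K(y)^q = \int_{\Sp} |\scalar{y,v}|^q \, d\pi(v) \qquad \forall y \in \R^n
\end{equation}
for some finite Borel measure $\pi$, called a generating measure. Equivalently, $(\R^n,h_K)$ is isometric to a subspace of $L^q$. The class $\Z_q$ consists of the limits of $n$-dimensional linear images of the unit balls $B_{q'}^N$ of $\ell_{q'}^N$, and it contains the origin-symmetric $L^q$-centroid and $L^q$-projection bodies. It decreases with $q$, from the class of all zonoids at $q=1$ to the class of centered ellipsoids at $q=2$. Set
\[
p_q := -n(q-1) .
\]

To describe the extremal pairs, recall that the Firey sum is defined by $h_{A +_q B}^q = h_A^q + h_B^q$. We call $L$ a \emph{$q$-split dilate} of $K$ if there are a decomposition $\R^n = E_1 \oplus \dots \oplus E_m$ with $m \geq 1$, origin-symmetric convex bodies $K_i$ in $E_i$, and numbers $c_i > 0$, such that
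\begin{equation} \label{eq:split}
K = K_1 +_q \dots +_q K_m \, , \qquad L = c_1 K_1 +_q \dots +_q c_m K_m .
\end{equation}
When $m=1$ this is an ordinary dilate.

\begin{thm} \label{thm:ineq}
Let $1 \leq q \leq 2$ and $K \in \Z_q$. Then the even $L^p$-Minkowski inequality (\ref{eq:M}) holds for every $p \geq p_q$. Moreover:
\begin{enumerate}
\item If $q>1$ and $p > p_q$, equality holds if and only if $L$ is a dilate of $K$.
\item If $1<q<2$ and $p = p_q$, equality holds if and only if $L$ is a $q$-split dilate of $K$.
\item For $K = B_{q'}^n$, the inequality fails for every $p < p_q$.
\end{enumerate}
\end{thm}

The corresponding statement for the Minkowski problem concerns all solutions, and not only the extremizers of (\ref{eq:M}).

\begin{thm} \label{thm:unique}
Let $1 < q \leq 2$, $K \in \Z_q$ and $L \in \K_e$.
\begin{enumerate}
\item If $p_q < p < 0$, then $S_p L = S_p K$ if and only if $L = K$.
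\item If $q<2$ and $p = p_q$, then $S_p L = S_p K$ if and only if $L$ is a $q$-split dilate of $K$ and $V(L) = V(K)$.
\end{enumerate}
\end{thm}

Part (2) is a Liouville theorem: it classifies the even $q$-homogeneous convex solutions $f$ of $\det D^2 f = \det D^2 (h_K^q/q)$ on $\R^n$. Both theorems apply to every member of $\Z_q$. In particular, the curvature of $K$ is allowed to vanish.

Linearizing (\ref{eq:M}) gives a spectral gap for the Hilbert--Brunn--Minkowski operator $\Delta_K$ of \cite{KM}, identified in \cite{Milman} with the centro-affine Laplacian. Denote by $\lambda_{1,e}(-\Delta_K)$ its first non-zero eigenvalue on even functions.

\begin{corollary} \label{cor:gap}
If $1 \leq q \leq 2$ and $K \in \Z_q$ has a $C^2$ boundary with positive curvature, then
\[
\lambda_{1,e}(-\Delta_K) \geq q n .
\]
\end{corollary}

For comparison, the local form of the log-Minkowski inequality is $\lambda_{1,e} \geq n$, while $\lambda_{1,e} \leq 2n$ for every smooth origin-symmetric body of positive curvature \cite{MilmanIso}.

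Theorem \ref{thm:ineq} also has a functional form, which for $q=2$ is Ball's functional Blaschke--Santal\'o inequality \cite{Ball}. Here $\varphi^*$ denotes the Legendre transform.

\begin{corollary} \label{cor:functional}
Let $1 < q \leq 2$, $K \in \Z_q$ and $\Phi_K := \norm{\cdot}_K^{q'}/q'$. For every even convex $\varphi : \R^n \to (-\infty,\infty]$ with $0 < \int e^{-\varphi} < \infty$,
\[
\brac{\int_{\R^n} e^{-\varphi(x)} dx}^{\frac{1}{q'}} \brac{\int_{\R^n} e^{-(q-1) \varphi^*(\nabla \Phi_K(x))} dx}^{\frac{1}{q}} \leq \int_{\R^n} e^{-\Phi_K(x)} dx ,
\]
with equality for $\varphi = \Phi_K$.
\end{corollary}

Finally, every zonoid is close to an $L^q$-zonoid when $q$ is close to $1$. This yields isomorphic and isometric results in a range of negative $p$ which is nearly linear in the dimension.

\begin{thm}[Isomorphic and isometric $L^p$-Minkowski for zonoids] \label{thm:iso}
Let $Z \in \K_e$ be a zonoid, let $1 < \gamma \leq \sqrt{n}$, and set
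\[
p(\gamma) := - n \, \frac{\log \gamma}{\log (n/\gamma)} .
\]
There exists $K \in \K_e$ with $Z \subset K \subset \gamma Z$ which satisfies (\ref{eq:M}) for all $p \geq p(\gamma)$, and (\ref{eq:U}) for all $p \in (p(\gamma),0)$.
\end{thm}

Two restrictions should be stated. We do not determine the optimal exponent for an arbitrary $K \in \K_e$. Also, the symmetry of $L$ is essential to our argument, and we prove nothing about non-symmetric solutions.

\subsection{Comparison with previous work}

The inequalities at the two endpoints of Theorem \ref{thm:ineq} were known. The case $q=2$ is the Blaschke--Santal\'o inequality for origin-symmetric bodies. The case $q=1$ is the log-Minkowski inequality for zonoids, due to van Handel \cite{vanHandel} (see also Xi \cite{Xi}), and now contained in \cite{OpenAI}. We recover both as limits. For a Euclidean ball, uniqueness for $-n<p<1$ was proved by Brendle--Choi--Daskalopoulos \cite{BCD}, with no symmetry assumption on $L$.

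For $p<0$ and general anisotropies, the available results assume curvature pinching. They originate in the work of E.~Milman \cite{Milman}, which is the starting point of this paper. In the improved form due to Ivaki--Milman \cite{IM2}, the assertion is that (\ref{eq:U}) and (\ref{eq:M}) hold for $1 - \frac{n+1}{\Gamma} \leq p < 1$, provided that $K$ is smooth and the eigenvalues of $D^2 \norm{\cdot}_K^2$ lie in an interval $[\alpha, \Gamma \alpha]$. This reaches negative $p$ only when $\Gamma < n+1$, whereas $\Gamma$ is unbounded on the smooth members of $\Z_q$ for every $q<2$. Those works establish a local spectral estimate and then appeal to a local-to-global principle. We proceed in the opposite order, and use no such principle.

The isomorphic theorem of \cite[Theorem 1.5]{Milman} applies to all origin-symmetric bodies. When the Banach--Mazur distance to the ball is of order $\sqrt{n}$, it allows $p$ of order $-\gamma^2$ at distance $\gamma \geq 8$. Theorem \ref{thm:iso} is limited to zonoids, but allows $p$ of order $-n/\log n$ at any fixed distance $\gamma>1$.

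The closest earlier result is due to Colesanti--Kolesnikov--Livshyts--Rotem \cite{CKLR}. They introduced the functional inequality of Corollary \ref{cor:functional}, asked for which homogeneous potentials it holds, and proved it by symmetrization for a class of unconditional potentials which includes the powers $\norm{\cdot}_r^r$ of the $\ell_r$-norms, $r \geq 2$. The inequality in Theorem \ref{thm:ineq} for the single body $B_{q'}^n$ is therefore theirs. Its relation to local $L^p$-Brunn--Minkowski inequalities is developed in \cite{KLR}. A general $L^q$-zonoid has no hyperplane of symmetry, and to our knowledge Theorem \ref{thm:ineq} is the first sharp result for $p<0$ that does not require any.

Finally, our results do not rely on \cite{OpenAI} or \cite{LSX}.

\subsection{The cofactor matrix as a Gaussian mixture}

Fix $1<q<2$ and $p = p_q$, and put $\theta = q-1$. Write $u = h_K^q/q$ and $f = h_L^q/q$, with Hessians $g$ and $G$. For this choice of $p$, the equation $S_p L = S_p K$ takes the form
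\[
\det G = \det g \quad \text{on } \R^n .
\]
Let $d\nu = e^{-\theta f} \det g \, dy$. An integration by parts, which uses the equation, gives
\begin{equation} \label{eq:intro-upper}
\int \tr (g G^{-1}) \, d\nu \leq q \int u \, d\nu .
\end{equation}
Our main observation is that the reverse inequality holds for \emph{every} even convex $f$. Indeed, $g$ is a superposition of rank-one matrices with weights $|\scalar{y,v}|^{q-2}$, and for $q<2$ these weights are mixtures of centered Gaussian functions. By the Cauchy--Binet formula, the cofactor matrix of $g$ is then a mixture of \emph{constant} matrices $\xi \otimes \xi$, each multiplied by a centered Gaussian function. We apply the Brascamp--Lieb inequality \cite{BL} to the odd function $\partial_\xi u$ on each component, and sum. The result is the reverse of (\ref{eq:intro-upper}). Consequently, the additional convexity contributed by the Gaussian factors must have been of no use, and this forces $G$ to agree with $g$ up to a scalar on each direct summand.

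Several ideas here come from earlier work. Applying a Poincar\'e inequality to the odd partial derivatives of an even function goes back to Cordero-Erausquin--Fradelizi--Maurey \cite{CFM}. It was carried over to the centro-affine setting in \cite{Milman}, where the mismatch between the centro-affine metric and a constant one was identified as the obstacle, and was overcome by pinching. The cofactor decomposition removes this mismatch with no loss. Testing an inequality directly on an unknown solution is the method of Ivaki--Milman \cite{IM1} for isotropic problems. Mixtures of even log-concave weights were exploited in related questions in \cite{ENT,BK,CR}.

\medskip

Section \ref{sec:prelim} contains preliminaries, including the reformulation of the Minkowski problem on $\R^n$. The mixture formula is obtained in Section \ref{sec:zonoids}, and the two opposite inequalities in Section \ref{sec:two}. Theorem \ref{thm:unique} is proved in Section \ref{sec:unique}, Theorem \ref{thm:ineq} and its corollaries in Section \ref{sec:ineq}, and Theorem \ref{thm:iso} in Section \ref{sec:iso}.

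\section{Preliminaries} \label{sec:prelim}

\subsection{Notation}

Lebesgue measure on $\Sp$ is denoted by $\Leb$. For $K \in \K_e$, $\norm{\cdot}_K$ is the norm with unit ball $K$, and $K^\circ = \{h_K \leq 1\}$ is the polar body. For a symmetric matrix $A$ we write $A(a,b) = \scalar{Aa,b}$, and $\cof A = (\det A) A^{-1}$ when $A$ is invertible. Unless another measure is specified, ``a.e.'' refers to Lebesgue measure.

\subsection{Brunn--Minkowski theory}

We use the following standard facts \cite{Schneider}. The measure $S_p K$ is homogeneous of degree $n-p$ in $K$, depends weakly continuously on $K \in \K_e$, and satisfies $\int h_K^p \, dS_p K = n V(K)$. If $L \in \K_e$, $\phi \in C(\Sp)$ is even, and $L_t \in \K_e$ is the largest convex body with $h_{L_t} \leq h_L e^{t \phi}$, then Aleksandrov's lemma states that
\begin{equation} \label{eq:Aleksandrov}
\left. \frac{d}{dt} \right|_{t=0} V(L_t) = \int_{\Sp} \phi \, h_L \, dS_L .
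\end{equation}

Given $p<0$ and a non-zero finite even measure $\mu$ on $\Sp$, consider the dilation-invariant functional
\[
J_\mu(L) := V(L)^{-p/n} \int_{\Sp} h_L^p \, d\mu \, , \qquad L \in \K_e .
\]
Inequality (\ref{eq:M}) says precisely that $K$ maximizes $J_\mu$ for $\mu = S_p K$. The next lemma is well known \cite{ChouWang}; we include its short proof.

\begin{lemma} \label{lem:variational}
Let $-n<p<0$.
\begin{enumerate}
\item Every maximizer $L$ of $J_\mu$ on $\K_e$ has a dilate $\tilde L$ with $S_p \tilde L = \mu$.
\item If $\mu$ has a bounded density with respect to $\Leb$, then a maximizer exists.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) With $L_t$ as above we have $h_{L_t}^p \geq h_L^p e^{pt\phi}$, since $p<0$. Hence the function $t \mapsto V(L_t)^{-p/n} \int h_L^p e^{pt\phi} d\mu$ is maximal at $t=0$. Differentiating and using (\ref{eq:Aleksandrov}), we find that $h_L S_L$ is a positive multiple of $h_L^p \mu$. It remains to rescale $L$.

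(2) Let $L_j$ be a maximizing sequence with $V(L_j)=1$. By John's theorem, $\int h_{L_j}^{-n} d\Leb = n V(L_j^\circ) \leq C_n$. Suppose that $R_j e_j \in L_j$ along a subsequence, with $e_j \in \Sp$ and $R_j \to \infty$. For $\delta>0$, H\"older's inequality gives
\[
\int_{\Sp} h_{L_j}^p \, d\Leb \leq (R_j \delta)^p \, \Leb(\Sp) + C_n^{|p|/n} \, \Leb\{ \omega : |\scalar{\omega,e_j}| < \delta \}^{1-|p|/n} .
\]
Letting $j \to \infty$ and then $\delta \to 0$, we get $J_\mu(L_j) \to 0$, which is impossible. So the $L_j$ are uniformly bounded, and a subsequence converges to a body of volume one, which is a maximizer.
\end{proof}

\subsection{Convex functions and Monge--Amp\`ere measures} \label{subsec:MA}

Let $f : \R^n \to \R$ be convex, and let $M_f(A) := V(\partial f(A))$ be its Monge--Amp\`ere measure. We need the following facts; see \cite[Section 4 and Appendix]{McCann} and \cite[Chapter 2]{Figalli}.
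\begin{enumerate}
\item[(F1)] $f$ is twice differentiable a.e.\ in the sense of Alexandrov. Its pointwise Hessian $G$ is the density of the absolutely continuous part of the distributional Hessian, which is a positive semi-definite matrix-valued measure.
\item[(F2)] The absolutely continuous part of $M_f$ has density $\det G$. If $f \in C^2$, then $M_f = \det G \, dy$. If $f_k \to f$ locally uniformly, then $M_{f_k} \to M_f$ against compactly supported continuous functions.
\item[(F3)] If $f$ is twice differentiable at $y$ and $G(y)>0$, then $f^*$ is twice differentiable at $\nabla f(y)$, with Hessian $G(y)^{-1}$.
\end{enumerate}

Now fix $1<q \leq 2$, and set
\[
\theta := q-1 = \frac{1}{q'-1} \, , \qquad p := p_q = -n \theta .
\]
To $L \in \K_e$ we associate the pair of Legendre dual functions
\[
f_L := \frac{h_L^q}{q} \, , \qquad \Phi_L := \frac{\norm{\cdot}_L^{q'}}{q'} .
\]
At each point of differentiability $h_L(\nabla \Phi_L(x)) = \norm{x}_L^{q'-1}$, and therefore
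\begin{equation} \label{eq:Phi-f}
\Phi_L(x) = \theta f_L(\nabla \Phi_L(x)) .
\end{equation}
We abbreviate $M_L := M_{f_L}$. Since $x \in \partial f_L(y)$ if and only if $y \in \partial \Phi_L(x)$, the measure $M_L$ is the push-forward of Lebesgue measure under $\nabla \Phi_L$.

\begin{lemma} \label{lem:polar}
For every non-negative Borel function $\phi$ on $\R^n$,
\[
\int_{\R^n} \phi \, dM_L = \theta \int_{\Sp} \int_0^\infty \phi(\rho \omega) \, \rho^{n\theta-1} \, d\rho \; dS_p L(\omega) .
\]
In particular, $S_p L = S_p K$ if and only if $M_L = M_K$.
\end{lemma}
\begin{proof}
Write $x = sz$ with $s>0$ and $z \in \partial L$. Let $\omega$ be the outer unit normal at $z$, which is unique for $\mathcal{H}^{n-1}$-a.e.\ $z$. Then $dx = s^{n-1} ds \; h_L(\omega) \, d\mathcal{H}^{n-1}(z)$, and $\nabla \Phi_L(x) = \rho \omega$ with $\rho = s^{1/\theta}/h_L(\omega)$. Thus $s^{n-1} ds = \theta \, h_L(\omega)^{n\theta} \rho^{n\theta-1} d\rho$, and the formula follows because $1 + n\theta = 1-p$.
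\end{proof}

\begin{lemma} \label{lem:split}
If $L$ is a $q$-split dilate of $K$ as in (\ref{eq:split}), and $\delta := \prod_i c_i^{\dim E_i}$, then
\[
V(L) = \delta \, V(K) \qquad \text{and} \qquad S_p L = \delta^q \, S_p K .
\]
\end{lemma}
\begin{proof}
Let $P_i$ be the projections associated with the decomposition. Then $L = (\sum_i c_i P_i) K$, which gives the first claim. Put $\Phi_i(x) = \norm{P_i x}_{K_i}^{q'}/q'$. By duality, $\Phi_K = \sum_i \Phi_i$ and $\Phi_L = \sum_i c_i^{-q'} \Phi_i$. Since $\nabla \Phi_i$ is homogeneous of degree $q'-1$, and $q(q'-1) = q'$, we have $\nabla \Phi_L(x) = \nabla \Phi_K(Dx)$ for a.e.\ $x$, where $D = \sum_i c_i^{-q} P_i$. Hence $M_L = (\det D)^{-1} M_K = \delta^q M_K$, and Lemma \ref{lem:polar} applies.
\end{proof}

\section{$L^q$-zonoids} \label{sec:zonoids}

A generating measure is never concentrated on a proper subspace, as $h_K>0$ on $\Sp$. The class $\Z_q$ is invariant under $GL_n$: a generating measure of $AK$ is obtained by pushing forward $|Av|^q d\pi(v)$ under $v \mapsto Av/|Av|$.

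\subsection{Lowering the exponent}

The inclusion $\Z_q \subset \Z_{\tilde q}$ for $\tilde q<q$ is classical. We need the following precise form of it.

\begin{lemma} \label{lem:stable}
Let $1 \leq \tilde q < q \leq 2$ and $K \in \Z_q$. Then $K \in \Z_{\tilde q}$, with a generating measure which is absolutely continuous with respect to $\Leb$.
\end{lemma}
\begin{proof}
By (\ref{eq:zonoid}), $e^{-h_K^q}$ is the characteristic function of a symmetric $q$-stable random vector $X$ \cite[Chapter 2]{ST}. This function is integrable, so $X$ has a density. The variable $\scalar{y,X}$ is distributed as $h_K(y) X_0$, where $X_0$ has characteristic function $e^{-|t|^q}$, and $c := \mathbb{E} |X_0|^{\tilde q}$ is finite since $\tilde q<q$. Thus $h_K(y)^{\tilde q} = c^{-1} \mathbb{E} |\scalar{y,X}|^{\tilde q}$. Integrating in polar coordinates gives the required measure.
\end{proof}

\subsection{The Hessian and its cofactor matrix} \label{subsec:cof}

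From here until the end of Section \ref{sec:two}, we fix $1<q<2$ and $K \in \Z_q$ with generating measure $\pi$, and keep the notation $\theta = q-1$, $p = p_q$. Let $\psi(t) := |t|^q/q$, so that $\psi''(t) = \theta |t|^{q-2}$, and put
\[
u(y) := f_K(y) = \int_{\Sp} \psi(\scalar{y,v}) \, d\pi(v) \, , \qquad g(y) := \int_{\Sp} \psi''(\scalar{y,v}) \, v \otimes v \, d\pi(v) .
\]
Since $\psi''$ is locally integrable, Fubini's theorem shows that $\int \psi''(\scalar{y,v}) \, d\pi(v) < \infty$ for a.e.\ $y$, that $g \in L^1_{loc}$, and that $g$ is the distributional Hessian of the $C^1$ function $u$. At a.e.\ $y$, the matrix $g(y)$ is positive definite, and
\begin{equation} \label{eq:Euler}
g(y) \, y = \theta \, \nabla u(y) \, , \qquad \scalar{y, \nabla u(y)} = q \, u(y) .
\end{equation}

\begin{lemma} \label{lem:density}
We have $M_K = \det g \, dy$ on $\R^n$, and $S_p K = \theta^{-1} \det g \; \Leb$ on $\Sp$. In particular, $V_K$ has full support. If $\pi$ has a bounded density, then so does $S_p K$.
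\end{lemma}
\begin{proof}
Let $\psi_k$ be the even $C^2$ function with $\psi_k(0)=0$ and $\psi_k'' = \min(\psi'',k)$. Define $u_k$ and $g_k$ from $\psi_k$ as above. Then $u_k \in C^2$ is convex, $u_k \to u$ locally uniformly, and $\det g_k$ increases to $\det g$ a.e. The first claim follows from (F2) and monotone convergence. The second follows from Lemma \ref{lem:polar}, as $\det g$ is homogeneous of degree $n(q-2) = n\theta - n$. If $\pi$ has a bounded density then $g$ is bounded on $\Sp$, because $\int_{\Sp} |\scalar{\omega,v}|^{q-2} d\Leb(v)$ is finite and independent of $\omega \in \Sp$.
\end{proof}

Let $\Omega$ be the set of tuples $\sigma = (v_1,\ldots,v_{n-1},t_1,\ldots,t_{n-1})$, where the $v_j \in \Sp$ are linearly independent and $t_j>0$. For $\sigma \in \Omega$, define a vector $\xi_\sigma$ and a matrix $T_\sigma$ by
\[
\scalar{\xi_\sigma , w} = \det(v_1,\ldots,v_{n-1},w) \quad \forall w \in \R^n \, , \qquad T_\sigma := \sum_{j=1}^{n-1} t_j \, v_j \otimes v_j .
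\]
Note that $T_\sigma \geq 0$ and $\ker T_\sigma = \R \xi_\sigma$.

\begin{prop}[Mixture formula] \label{prop:mixture}
There is a constant $c_{n,q}>0$ such that, for the measure $d\Lambda := c_{n,q} \prod_{j=1}^{n-1} t_j^{-q/2} \, dt_j \, d\pi(v_j)$ on $\Omega$ and for a.e.\ $y$,
\begin{equation} \label{eq:mixture}
\cof g(y) = \int_\Omega \xi_\sigma \otimes \xi_\sigma \; e^{-\frac{1}{2} T_\sigma(y,y)} \, d\Lambda(\sigma) .
\end{equation}
\end{prop}
\begin{proof}
For a finite measure $\eta$ on $\Sp$, the Cauchy--Binet formula reads
\[
\det \int v \otimes v \, d\eta = \frac{1}{n!} \int \det(v_1,\ldots,v_n)^2 \, d\eta(v_1) \cdots d\eta(v_n) .
\]
Apply it to $\eta = \psi''(\scalar{y,\cdot}) \pi + s \delta_w$, where $w \in \Sp$, and compare the coefficients of $s$. This gives
\[
(\cof g(y))(w,w) = \frac{1}{(n-1)!} \int \det(v_1,\ldots,v_{n-1},w)^2 \prod_{j=1}^{n-1} \psi''(\scalar{y,v_j}) \, d\pi(v_j) .
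\]
Linearly dependent tuples contribute nothing. Since $q<2$,
\[
\int_0^\infty e^{-t s^2/2} \, t^{-q/2} \, dt = 2^{1-q/2} \, \Gamma(1-q/2) \, |s|^{q-2} \qquad \forall s \neq 0 .
\]
Substituting this in each of the $n-1$ factors proves (\ref{eq:mixture}).
\end{proof}

\section{Two opposite inequalities} \label{sec:two}

\subsection{The Brascamp--Lieb inequality for odd functions}

Neither the unknown body nor our test functions need be smooth, so we begin with a suitable version of the Brascamp--Lieb inequality.

\begin{lemma} \label{lem:BL}
Let $W : \R^n \to \R$ be even and convex, with pointwise Hessian $H>0$ a.e. Let $F \in W^{1,1}_{loc}(\R^n)$ be continuous and odd. Then
\[
\int_{\R^n} F^2 e^{-W} dy \leq \int_{\R^n} H^{-1}(\nabla F, \nabla F) \, e^{-W} dy .
\]
\end{lemma}
\begin{proof}
We may assume that the right-hand side is finite, so that $Q := H^{-1}(\nabla F,\nabla F) \in L^1_{loc}$. Let a subscript $\eps$ denote convolution with a standard even mollifier. Then $W_\eps$ is smooth and even, $F_\eps$ is smooth and odd, and $D^2 W_\eps \geq H_\eps > 0$ by (F1). For each fixed $a \in \R^n$ we have $2 \scalar{\nabla F, a} - H(a,a) \leq Q$ a.e., and hence
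\[
2 \scalar{\nabla F_\eps , a} - D^2 W_\eps(a,a) \leq Q_\eps
\]
everywhere. Maximizing over $a$, we get $(D^2 W_\eps)^{-1}(\nabla F_\eps,\nabla F_\eps) \leq Q_\eps$.

The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that for a probability measure $e^{-U} dy$ with $U \in C^2$ and $D^2 U>0$, the variance of a $C^1$ function $\phi \in L^2$ is at most the mean of $(D^2 U)^{-1}(\nabla \phi,\nabla \phi)$. It also holds for the restriction of $e^{-W_\eps}$ to the ball $B_R = \{|y| \leq R\}$: add $k(|y|^2-R^2)_+^3$ to the potential, cut off $\phi$ outside a neighborhood of $B_R$, and let $k \to \infty$. The odd function $F_\eps$ has mean zero, so
\[
\int_{B_R} F_\eps^2 \, e^{-W_\eps} dy \leq \int_{B_R} Q_\eps \, e^{-W_\eps} dy .
\]
On $B_R$ we have $F_\eps \to F$ and $W_\eps \to W$ uniformly, and $Q_\eps \to Q$ in $L^1$. Let $\eps \to 0$ and then $R \to \infty$.
\end{proof}

\subsection{The lower bound}

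The following inequality holds for arbitrary even convex functions; no equation is assumed.

\begin{prop} \label{prop:lower}
Let $f : \R^n \to \R$ be even and convex, with pointwise Hessian $G>0$ a.e., and put $d\nu := e^{-\theta f} \det g \, dy$. Then
\begin{equation} \label{eq:lower}
q \int u \, d\nu \leq \int \tr (g G^{-1}) \, d\nu .
\end{equation}
If both sides are finite and equal, then for a.e.\ $y$, every $v \in \supp \pi$ is an eigenvector of $g(y) G(y)^{-1}$.
\end{prop}
\begin{proof}
Given $\sigma \in \Omega$, apply Lemma \ref{lem:BL} with
\[
W_\sigma(y) = \theta f(y) + \tfrac{1}{2} T_\sigma(y,y) \, , \qquad F = \scalar{\nabla u, \xi_\sigma} .
\]
Here $\nabla F = g \xi_\sigma$, and so
\begin{align}
\nonumber \int \scalar{\nabla u,\xi_\sigma}^2 \, e^{-W_\sigma} dy & \leq \int (\theta G + T_\sigma)^{-1}(g \xi_\sigma, g \xi_\sigma) \, e^{-W_\sigma} dy \\
\label{eq:drop} & \leq \int (\theta G)^{-1}(g \xi_\sigma, g \xi_\sigma) \, e^{-W_\sigma} dy .
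\end{align}
We integrate with respect to $\Lambda$, using (\ref{eq:mixture}) and Tonelli's theorem. By (\ref{eq:Euler}), $(\cof g) \nabla u = \theta^{-1} (\det g) \, y$, so the first expression becomes
\[
\int (\cof g)(\nabla u,\nabla u) \, e^{-\theta f} dy = \frac{q}{\theta} \int u \, d\nu .
\]
The last expression becomes
\[
\frac{1}{\theta} \int \tr (g G^{-1} g \cof g) \, e^{-\theta f} dy = \frac{1}{\theta} \int \tr (g G^{-1}) \, d\nu .
\]
This proves (\ref{eq:lower}).

Assume now that the two sides are finite and equal. Then the two integrands compared in (\ref{eq:drop}) agree for $\Lambda \otimes dy$-a.e.\ $(\sigma,y)$. At such a point, put $a = g \xi_\sigma$ and $b = (\theta G + T_\sigma)^{-1} a$. Then
\[
(\theta G + T_\sigma)^{-1}(a,a) = 2\scalar{a,b} - \theta G(b,b) - T_\sigma(b,b) \leq (\theta G)^{-1}(a,a) - T_\sigma(b,b) .
\]
Hence $T_\sigma b = 0$. This means that $b \in \R \xi_\sigma$ and $b = (\theta G)^{-1} a$, so $\xi_\sigma$ is an eigenvector of $G^{-1} g$.

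By Fubini's theorem, for a.e.\ $y$ we have $(G^{-1} g \, \xi) \wedge \xi = 0$ for $\pi^{\otimes (n-1)}$-a.e.\ tuple $(v_1,\ldots,v_{n-1})$, where $\xi$ is the cross product of the tuple. For fixed $y$ this is a closed condition, so it holds for all tuples in $\supp \pi$. Now complete a given $v \in \supp \pi$ to a basis of $\R^n$ contained in $\supp \pi$. The cross products of its $(n-1)$-element subsets are non-zero multiples of the vectors of the dual basis. So $G^{-1} g$ is diagonal in the dual basis, and its transpose $g G^{-1}$ is diagonal in the original one.
\end{proof}

\subsection{The upper bound}

\begin{prop} \label{prop:upper}
Let $L \in \K_e$ satisfy $S_p L = S_p K$. Let $f = f_L$ and $\Phi = \Phi_L$, and let $G$ and $\nu$ be defined from $f$ as above. Then:
\begin{enumerate}
\item $\det G = \det g > 0$ a.e., and $D^2 \Phi(x) = G(\nabla \Phi(x))^{-1}$ for a.e.\ $x$.
\item We have
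\begin{equation} \label{eq:upper}
\int \tr (g G^{-1}) \, d\nu \leq q \int u \, d\nu < \infty .
\end{equation}
\item If equality holds in (\ref{eq:upper}), then the distributional Hessian of $\Phi$ is absolutely continuous.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemmas \ref{lem:polar} and \ref{lem:density}, $M_L = \det g \, dy$. Thus $\det G = \det g$ a.e.\ by (F2). Moreover, preimages of null sets under $\nabla \Phi$ are null. So for a.e.\ $x$, the function $f$ is twice differentiable at $y = \nabla \Phi(x)$ with $G(y)>0$, and then $x = \nabla f(y)$. Now (1) follows from (F3).

By (\ref{eq:Phi-f}), $\nu$ is the push-forward of $e^{-\Phi} dx$ under $\nabla \Phi$. Since $\nabla \Phi$ grows polynomially, $\int u \, d\nu$ is finite. Fix $v \in \Sp$, and note that $\partial_v \Phi \neq 0$ a.e., because $v^\perp$ is a null set. By (1),
\begin{equation} \label{eq:change}
\int \psi''(\scalar{y,v}) \, G^{-1}(v,v) \, d\nu(y) = \int \psi''(\partial_v \Phi) \, D^2 \Phi(v,v) \, e^{-\Phi} dx .
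\end{equation}
On a line parallel to $v$, write $\phi(s) = \Phi(x_0 + sv)$ and $w = \psi'(\phi')$, where $\phi'$ is the right derivative. The function $w$ is non-decreasing and of polynomial growth. On almost every such line, its derivative equals $\psi''(\partial_v \Phi) D^2 \Phi(v,v)$ for a.e.\ $s$. Integrating by parts,
\begin{equation} \label{eq:line}
\int_\R w' e^{-\phi} ds \leq \int_\R e^{-\phi} \, dw = \int_\R w \, \phi' e^{-\phi} ds = \int_\R |\phi'|^q e^{-\phi} ds ,
\end{equation}
with equality if and only if $w$ is locally absolutely continuous. Integrating over all lines parallel to $v$, we see that (\ref{eq:change}) is at most $\int |\scalar{y,v}|^q d\nu(y)$. Integration with respect to $\pi$ now gives (\ref{eq:upper}).

If equality holds, then for $\pi$-a.e.\ $v$ it holds in (\ref{eq:line}) on almost every line parallel to $v$. The inverse of $\psi'$ is of class $C^1$, since $q'>2$. Hence $\phi'$ is locally absolutely continuous on those lines, and the measure $\partial_v^2 \Phi$ is absolutely continuous. The singular part of the distributional Hessian of $\Phi$ is positive semi-definite, and we have shown that it vanishes on $(v,v)$ for a set of $v$ spanning $\R^n$. It is therefore zero.
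\end{proof}

\section{Uniqueness in the even $L^p$-Minkowski problem} \label{sec:unique}

We first treat the critical exponent.

\begin{prop} \label{prop:critical}
Let $1<q<2$ and $p = p_q$, and let $K \in \Z_q$ have generating measure $\pi$. Let $\R^n = E_1 \oplus \dots \oplus E_m$ be a decomposition into non-zero subspaces with $\supp \pi \subset \bigcup_i E_i$, for which $m$ is as large as possible. Define $K_i \subset E_i$ by
\[
h_{K_i}(y)^q = \int_{\Sp \cap E_i} |\scalar{y,v}|^q \, d\pi(v) .
\]
If $L \in \K_e$ and $S_p L = S_p K$, then (\ref{eq:split}) holds for some $c_i>0$ with $\prod_i c_i^{\dim E_i} = 1$. In particular, $L=K$ if $\pi$ is absolutely continuous.
\end{prop}
\begin{proof}
The equation $M_L = M_K$ is preserved when the same linear map is applied to $K$ and $L$. We may therefore assume that the $E_i$ are mutually orthogonal. Write $y = (y_1,\ldots,y_m)$ accordingly, and let $n_i = \dim E_i$. Then $u(y) = \sum_i u_i(y_i)$ with $u_i = h_{K_i}^q/q$, and $g(y) = \bigoplus_i g_i(y_i)$.

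Let $f = f_L$ and $\Phi = \Phi_L$. By Propositions \ref{prop:lower} and \ref{prop:upper}, equality holds in both (\ref{eq:lower}) and (\ref{eq:upper}), and both sides are finite.

Equality in (\ref{eq:lower}) shows that for a.e.\ $y$, the set $\supp \pi$ consists of eigenvectors of $g G^{-1}$. The set $\supp \pi \cap E_i$ spans $E_i$. Grouping its elements by eigenvalue thus decomposes $E_i$ into a direct sum of subspaces whose union contains $\supp \pi \cap E_i$. By maximality of $m$, there is only one summand. So $g G^{-1}$ is a scalar on each $E_i$, and there are positive functions $\lambda_i$ such that
\begin{equation} \label{eq:blocks}
G(y) = \bigoplus_{i=1}^m \lambda_i(y) \, g_i(y_i) \, , \qquad \prod_{i=1}^m \lambda_i(y)^{n_i} = 1 \qquad \text{for a.e.\ } y .
\end{equation}
The second identity is just $\det G = \det g$.

Equality in (\ref{eq:upper}) shows that the distributional Hessian of $\Phi$ is the function $G(\nabla \Phi(x))^{-1}$, which is block-diagonal by (\ref{eq:blocks}). Hence $\Phi$ is a sum of functions of the separate blocks of variables, and so is its Legendre transform $f$. Consequently, $\lambda_i$ depends only on $y_i$, up to a null set. The second identity in (\ref{eq:blocks}) then forces each $\lambda_i$ to be a.e.\ constant.

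Put $c_i = \lambda_i^{1/q}$ and $\tilde K = c_1 K_1 +_q \dots +_q c_m K_m$. The distributional Hessian of $f_{\tilde K} = \sum_i \lambda_i u_i$ is $G \, dy$. By (F1), $f - f_{\tilde K}$ is therefore convex. It is also even and vanishes at the origin, so it is non-negative, and $\tilde K \subset L$. By Lemma \ref{lem:split}, $S_p \tilde K = S_p K = S_p L$. Since $p<0$,
\[
n V(L) = \int_{\Sp} h_L^p \, dS_p L \leq \int_{\Sp} h_{\tilde K}^p \, dS_p \tilde K = n V(\tilde K) ,
\]
and we conclude that $L = \tilde K$.

Finally, a non-zero absolutely continuous measure is not supported on finitely many proper subspaces. In that case $m=1$ and $c_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Part (2) follows from Proposition \ref{prop:critical} and Lemma \ref{lem:split}. For part (1), let $\tilde q := 1 - p/n$, so that $1 < \tilde q < q \leq 2$ and $p = p_{\tilde q}$. By Lemma \ref{lem:stable}, $K$ is an $L^{\tilde q}$-zonoid with an absolutely continuous generating measure. Proposition \ref{prop:critical}, applied with $\tilde q$, gives $L=K$.
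\end{proof}

\section{The even $L^p$-Minkowski inequality} \label{sec:ineq}

\subsection{Proof of Theorem \ref{thm:ineq}}

\emph{The critical inequality.} Let $1<q<2$ and $p = p_q \in (-n,0)$. Assume first that $\pi$ has a bounded density. By Lemma \ref{lem:density}, so does $\mu = S_p K$. By Lemma \ref{lem:variational}, $J_\mu$ has a maximizer $L$, which we may rescale so that $S_p L = S_p K$. Proposition \ref{prop:critical} gives $L=K$. Thus $K$ maximizes $J_\mu$, which is (\ref{eq:M}).

A general $\pi$ is a weak limit of measures with bounded densities. The corresponding bodies converge to $K$, their cone-volume measures converge weakly to $V_K$, and (\ref{eq:M}) passes to the limit. By Jensen's inequality, it then holds for all $p \geq p_q$.

\smallskip
\emph{The endpoints.} If $K \in \Z_2$, then $K \in \Z_{\tilde q}$ for all $\tilde q \in (1,2)$ by Lemma \ref{lem:stable}. So (\ref{eq:M}) holds for $p>-n$, and by continuity for $p=-n$. If $K \in \Z_1$ has generating measure $\pi$, then the $L^{\tilde q}$-zonoids generated by $\pi$ converge to $K$ as $\tilde q \searrow 1$. Each of them satisfies (\ref{eq:M}) for $p \geq 0$, and hence so does $K$.

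\smallskip
\emph{Equality.} Dilates clearly give equality. Let $q>1$ and $p>p_q$. Equality in (\ref{eq:M}) forces the $L^p$ and $L^{p_q}$ means of $h_L/h_K$ to coincide, so that $h_L/h_K$ is constant $V_K$-a.e. As $V_K$ has full support, by Lemma \ref{lem:density} or because $K$ is an ellipsoid, $L$ is a dilate of $K$. This proves (1).

Let $1<q<2$ and $p=p_q$. If equality holds, then $L$ maximizes $J_{S_p K}$. By Lemma \ref{lem:variational} and Proposition \ref{prop:critical}, $L$ is a $q$-split dilate of $K$. Conversely, if $1<q \leq 2$ and $L$ is a $q$-split dilate of $K$, Lemma \ref{lem:split} gives
\[
\int_{\Sp} \brac{\frac{h_L}{h_K}}^p dV_K = \frac{1}{n} \int_{\Sp} h_L^p \, dS_p K = \delta^{-q} V(L) = V(K) \, \delta^{1-q} = V(K) \brac{\frac{V(L)}{V(K)}}^{\frac{p}{n}} ,
\]
which is equality in (\ref{eq:M}). This proves (2).

\smallskip
\emph{Sharpness.} Let $K = B_{q'}^n$ and $L = DK$, where $D$ is a positive diagonal matrix which is not a multiple of the identity. Then equality holds in (\ref{eq:M}) at $p=p_q$: by the last computation if $q>1$, and by inspection if $q=1$. The ratio $h_L/h_K$ is not constant on $\supp V_K$, so the left-hand side of (\ref{eq:M}) is strictly increasing in $p$. This proves (3). \qed

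\subsection{The spectral gap}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Normalize $V(K)=1$. Let $z \in C^2(\Sp)$ be even with $\int z \, dV_K = 0$, and put $\mathcal{E}(z) = \int (-\Delta_K z) z \, dV_K$. For small $\eps$, $h_K(1+\eps z)$ is the support function of a body $L_\eps \in \K_e$. The second variation formula for volume \cite{KM}, with $\Delta_K$ normalized as in \cite{Milman}, gives
\[
V(L_\eps)^{1/n} = 1 + \frac{\eps^2}{2} \brac{ (n-1) \int z^2 dV_K - \mathcal{E}(z) } + O(\eps^3) .
\]
The left-hand side of (\ref{eq:M}) equals $1 + \frac{\eps^2}{2} (p-1) \int z^2 dV_K + O(\eps^3)$. Taking $p=p_q$ and comparing, we obtain $\mathcal{E}(z) \geq (n-p_q) \int z^2 dV_K = qn \int z^2 dV_K$.
\end{proof}

\subsection{The functional form}

\begin{proof}[Proof of Corollary \ref{cor:functional}]
We follow Ball's level-set argument \cite{Ball}. Let $p = p_q$. By Lemma \ref{lem:polar}, $M_K$ is homogeneous of degree $n\theta$, and $M_K(L^\circ) = \frac{1}{n} \int h_L^p \, dS_p K$. The critical case of Theorem \ref{thm:ineq} can therefore be written as
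\begin{equation} \label{eq:Santalo-form}
V(L)^{q-1} \, M_K(L^\circ) \leq V(K)^q \qquad \forall L \in \K_e .
\end{equation}

Adding a constant to $\varphi$ does not affect the claim, so assume that $\varphi(0)=0$. Then $\varphi, \varphi^* \geq 0$. For $s,t>0$, let $A_s \in \K_e$ be the closure of $\{\varphi \leq s\}$, and let $B_t = \{ \theta \varphi^* \leq t \}$. Put $\tau = s/q' + t/q$. Since $\scalar{x,y} \leq \varphi(x) + \varphi^*(y)$ and $s + t/\theta = q' \tau$, we have $B_t \subset q' \tau A_s^\circ$. By (\ref{eq:Santalo-form}),
\[
\brac{e^{-s} V(A_s)}^{\frac{1}{q'}} \brac{e^{-t} M_K(B_t)}^{\frac{1}{q}} \leq e^{-\tau} (q' \tau)^{\frac{n}{q'}} V(K) = e^{-\tau} V(\{\Phi_K \leq \tau\}) .
\]
The one-dimensional Pr\'ekopa--Leindler inequality now yields
\[
\brac{\int e^{-\varphi} dx}^{\frac{1}{q'}} \brac{\int e^{-\theta \varphi^*} dM_K}^{\frac{1}{q}} \leq \int e^{-\Phi_K} dx .
\]
This is the assertion, as $M_K$ is the push-forward of Lebesgue measure under $\nabla \Phi_K$. Equality for $\varphi = \Phi_K$ follows from (\ref{eq:Phi-f}).
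\end{proof}

\section{Isomorphic and isometric results for zonoids} \label{sec:iso}

We use the standard change of density of Lewis \cite{Lewis}.

\begin{lemma} \label{lem:Lewis}
For every $Z \in \Z_1$ and $1<q \leq 2$, there exists $K \in \Z_q$ with $Z \subset K \subset n^{1-1/q} Z$.
\end{lemma}
\begin{proof}
Let $\pi$ generate $Z$. The function $A \mapsto \int |Av| \, d\pi(v)$ is a norm on matrices, so it attains its minimum on $SL_n$. At a minimizer, the matrix $\int |Av|^{-1} Av \otimes Av \, d\pi$ is a multiple of the identity. The assertion is invariant under $GL_n$, so we may replace $Z$ by a dilate of $AZ$, and assume that $\pi$ is a probability measure with $\int v \otimes v \, d\pi = \frac{1}{n} \mathrm{Id}$. Then
\[
\frac{|y|^2}{n} = \int \scalar{y,v}^2 d\pi \leq |y| \, h_Z(y) ,
\]
that is, $|y| \leq n \, h_Z(y)$. Let $K$ be the $L^q$-zonoid generated by $\pi$. Jensen's inequality gives $h_K \geq h_Z$, while
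\[
h_K(y)^q \leq |y|^{q-1} h_Z(y) \leq n^{q-1} h_Z(y)^q . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Define $q$ by $n^{1-1/q} = \gamma$. Then $q-1 = \log \gamma / \log(n/\gamma)$, which lies in $(0,1]$ because $1<\gamma \leq \sqrt{n}$, and $p_q = p(\gamma)$. Apply Theorems \ref{thm:ineq} and \ref{thm:unique} to the body $K$ of Lemma \ref{lem:Lewis}.
\end{proof}

\begin{rem}
The range in Theorem \ref{thm:iso} has the correct limiting values. As $\gamma \searrow 1$ we have $p(\gamma) \to 0$, as the cube requires. At $\gamma = \sqrt{n}$ we have $p(\gamma) = -n$, and $K$ is an ellipsoid. We do not know whether the factor $\log n$ is needed for fixed $\gamma$ if $K$ is allowed to be any origin-symmetric convex body.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ball} K.~Ball, \emph{Isometric problems in $\ell_p$ and sections of convex sets}, PhD thesis, University of Cambridge, 1986.

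\bibitem{BK} F.~Barthe and B.~Klartag, Spectral gaps, symmetries and log-concave perturbations, \emph{Bull. Hellenic Math. Soc.} 64 (2020), 1--31.

\bibitem{BLYZ12} K.~J.~B\"or\"oczky, E.~Lutwak, D.~Yang and G.~Zhang, The log-Brunn--Minkowski inequality, \emph{Adv. Math.} 231 (2012), 1974--1997.

\bibitem{BLYZ13} K.~J.~B\"or\"oczky, E.~Lutwak, D.~Yang and G.~Zhang, The logarithmic Minkowski problem, \emph{J. Amer. Math. Soc.} 26 (2013), 831--852.

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, \emph{J. Funct. Anal.} 22 (1976), 366--389.

\bibitem{BCD} S.~Brendle, K.~Choi and P.~Daskalopoulos, Asymptotic behavior of flows by powers of the Gaussian curvature, \emph{Acta Math.} 219 (2017), 1--16.

\bibitem{ChouWang} K.-S.~Chou and X.-J.~Wang, The $L_p$-Minkowski problem and the Minkowski problem in centroaffine geometry, \emph{Adv. Math.} 205 (2006), 33--83.

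\bibitem{CKLR} A.~Colesanti, A.~V.~Kolesnikov, G.~V.~Livshyts and L.~Rotem, On weighted Blaschke--Santal\'o and strong Brascamp--Lieb inequalities, preprint, 2024.

\bibitem{CFM} D.~Cordero-Erausquin, M.~Fradelizi and B.~Maurey, The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems, \emph{J. Funct. Anal.} 214 (2004), 410--427.

\bibitem{CR} D.~Cordero-Erausquin and L.~Rotem, Improved log-concavity for rotationally invariant measures of symmetric convex sets, \emph{Ann. Probab.} 51 (2023), 987--1003.

\bibitem{ENT} A.~Eskenazis, P.~Nayar and T.~Tkocz, Gaussian mixtures: entropy and geometric inequalities, \emph{Ann. Probab.} 46 (2018), 2908--2945.

\bibitem{Figalli} A.~Figalli, \emph{The Monge--Amp\`ere Equation and Its Applications}, European Mathematical Society, 2017.

\bibitem{vanHandel} R.~van Handel, The local logarithmic Brunn--Minkowski inequality for zonoids, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2327, Springer, 2023.

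\bibitem{IM1} M.~N.~Ivaki and E.~Milman, Uniqueness of solutions to a class of isotropic curvature problems, \emph{Adv. Math.} 435 (2023), 109350.

\bibitem{IM2} M.~N.~Ivaki and E.~Milman, $L^p$-Minkowski problem under curvature pinching, \emph{Int. Math. Res. Not.} (2024); arXiv:2307.16484.

\bibitem{KLR} A.~V.~Kolesnikov, G.~V.~Livshyts and L.~Rotem, On $p$-Brunn--Minkowski and Brascamp--Lieb inequalities, preprint, 2025.

\bibitem{KM} A.~V.~Kolesnikov and E.~Milman, Local $L^p$-Brunn--Minkowski inequalities for $p<1$, \emph{Mem. Amer. Math. Soc.} 277 (2022), no.~1360.

\bibitem{Lewis} D.~R.~Lewis, Finite dimensional subspaces of $L_p$, \emph{Studia Math.} 63 (1978), 207--212.

\bibitem{LSX} Y.~Liu, Q.~Sun and G.~Xiong, The centered logarithmic Brunn--Minkowski inequality, arXiv:2610.10152.

\bibitem{Lutwak} E.~Lutwak, The Brunn--Minkowski--Firey theory I: Mixed volumes and the Minkowski problem, \emph{J. Differential Geom.} 38 (1993), 131--150.

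\bibitem{McCann} R.~J.~McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997), 153--179.

\bibitem{Milman} E.~Milman, Centro-affine differential geometry and the log-Minkowski problem, arXiv:2104.12408.

\bibitem{MilmanIso} E.~Milman, A sharp centro-affine isospectral inequality of Szeg\"o--Weinberger type and the $L^p$-Minkowski problem, \emph{J. Differential Geom.} 127 (2024), 373--408.

\bibitem{OpenAI} OpenAI, The logarithmic Brunn--Minkowski conjecture, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{ST} G.~Samorodnitsky and M.~S.~Taqqu, \emph{Stable Non-Gaussian Random Processes}, Chapman \& Hall, 1994.

\bibitem{Schneider} R.~Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition, Cambridge University Press, 2014.

\bibitem{Xi} D.~Xi, The reverse-log-Brunn--Minkowski inequality, preprint, 2023.

\end{thebibliography}

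\end{document}
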